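\documentclass[12pt,oneside]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tT}{\widetilde T}
\newcommand{\n}{\mathbf{n}}
\newcommand{\epsi}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cost}{cost}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Laws of large numbers for the Eden model]{Laws of large numbers for the perimeter and topology of the Eden model in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Eden model grows a random cluster of cubes in $\R^d$ by attaching a uniformly chosen neighboring cube at each step. We prove that, for every $d\ge2$, the site perimeter, the Betti numbers, and the number of copies of any local boundary pattern at time $t$ converge almost surely to constants after division by $t^{(d-1)/d}$. The distribution of the change in a Betti number at a single step also converges. This confirms conjectures of Manin, Rold\'an and Schweinhart, with no assumption on the limit shape. The main step is to show that a flat growth front with a given normal has at most one ergodic stationary state.
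\end{abstract}
\maketitle

\section{Introduction}

In this paper we find the first-order asymptotics of the boundary of the Eden growth model. The model, proposed by Eden \cite{Eden} as a caricature of a colony of cells, lives on the cubical tiling of $\R^d$. One tile is occupied at time $1$. The vacant tiles that share a facet with an occupied tile form the \emph{site perimeter}, and at each step one of them, chosen uniformly, becomes occupied.

From far away the cluster looks like a growing convex body. This is the shape theorem of first-passage percolation \cite{Ri,CD,ADH}. From close by, its boundary is a porous layer full of small tunnels and voids, about which the shape theorem says very little. The perimeter at time $t$ has long been expected to have order $t^{(d-1)/d}$ \cite{Le}. Bouch \cite{Bo} improved the trivial bound on its mean by a small power of $t$. For bond first-passage percolation, Damron, Hanson and Lam \cite{DHL} obtained the expected order outside a set of times of small density. They also obtained it at all large times, up to logarithms, under an unproved curvature hypothesis.

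Manin, Rold\'an and Schweinhart \cite{MRS} began the study of the topology of this layer. They showed that, up to constants, each Betti number lies between $t^{(d-1)/d}$ and the perimeter. Lower bounds of this kind were later proved for other weights \cite{DGLS} and other graphs \cite{HMQW}. On the basis of simulations, they conjectured that the Betti numbers obey a strong law of large numbers and that their one-step changes have a limiting distribution.

Even with the order of magnitude in hand, two things could prevent convergence. The cluster might grow layer by layer, so that its perimeter oscillates. Or a flat piece of boundary might have several equilibrium states, among which the cluster wanders. In the plane there are tools bearing on both possibilities: passage times have divergent fluctuations \cite{NP,PP,El}, and geodesics are ordered \cite{DH,AH}. Strict convexity and differentiability of the planar exponential bond limit shape have also been announced \cite{OAI}. These results are all two-dimensional, and we use none of them. We exclude both possibilities in every dimension, using log-concavity and correlation inequalities.

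Informally, our results say that the boundary of the cluster is in local equilibrium. Each unit of area of the limit shape carries a definite amount of perimeter and of topology, which depends only on its normal direction.

\section{Main results}

Fix $d\ge2$. Let $A(t)$ be the union of the $t$ closed cubes occupied at time $t$. Let $P_d(t)$ be the size of its site perimeter, and $\beta_i(t)$ its $i$th Betti number over $\mathbb F_2$. Let $\cB$ be the limit shape, normalized as in Section~\ref{S:FPP}.

\begin{theorem}\label{main}
There are constants $C_{i,d}>0$, $1\le i\le d-1$, such that almost surely
\[
\frac{P_d(t)}{t^{(d-1)/d}}\to d\,\vol(\cB)^{1/d}
\qquad\text{and}\qquad
\frac{\beta_i(t)}{t^{(d-1)/d}}\to C_{i,d}.
\]
\end{theorem}

\begin{theorem}\label{jumps}
For $1\le i\le d-1$ and every integer $\ell$, the probability $\P(\beta_i(t)-\beta_i(t-1)=\ell)$ converges as $t\to\infty$. The limit is positive exactly when $-2^{d-1-i}\binom{d-1}{i}\le\ell\le2^{d-i}\binom{d-1}{i-1}$.
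\end{theorem}

These contain Conjectures 2 and 5 of \cite{MRS}, together with a sharp form of the perimeter conjecture. The new assertion is the convergence. Positivity then follows from the lower bounds in \cite{MRS}.

Both theorems come from a more general one. A \emph{local statistic} is a real function $f$ of subsets $A\subset\Z^d$ which depends only on the intersection of $A$ with a fixed finite set and satisfies $f(\emptyset)=f(\Z^d)=0$. Put $N_f(A)=\sum_xf(A-x)$. The site perimeter is of this form, and so is the number of copies of any pattern containing both occupied and vacant tiles.

\begin{theorem}\label{local}
For every local statistic $f$, the ratio $N_f(A(t))/t^{(d-1)/d}$ converges almost surely to a constant. For the site perimeter the constant is $d\vol(\cB)^{1/d}$.
\end{theorem}

The constant is an integral over $\partial\cB$; see \eqref{formula}. The proof rests on two results about the passage times $T(Y,F)$ between sets of sites, defined in Section~\ref{S:FPP}. The first rules out oscillation. It says that the density of a passage time cannot increase appreciably over a window of polynomial length.

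\begin{theorem}\label{smooth}
There is $\kappa=\kappa(d)\in(0,1)$ with the following property. Let $F\subset\Z^d$ be finite and nonempty, and let $L\ge L_0(F)$. For every nonempty $Y\subset\Z^d$, every interval $J\subset[L,3L]$ and all $0\le a\le L^\kappa$,
\[
\P(T(Y,F)\in J)\le e^{aL^{-\kappa}}\,\P(T(Y,F)\in J-a)+L^{-2}.
\]
\end{theorem}

The second rules out multiple equilibria. Call a random function $u:\Z^d\to\R$ with $u(0)=0$ a \emph{stationary front} if
\begin{enumerate}[label=(\roman*)]
\item its law is invariant under the shifts $(\tau_yu)(x)=u(x+y)-u(y)$, and
\item $u_+$ has the law of $T(Z,\cdot)$ for some random set $Z\ni0$ independent of the weights.
\end{enumerate}
One should think of $u(x)$ as the time at which an infinite front reaches $x$. By (i) and (ii), $u(x)$ is integrable and $\E u(x)=h\cdot x$ for a vector $h$, the \emph{slope}.

\begin{theorem}\label{unique}
If $\max_{x\in\cB}h\cdot x=1$, then any two ergodic stationary fronts of slope $h$ have the same law.
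\end{theorem}

Section~\ref{S:top} deduces Theorems \ref{main} and \ref{jumps} from Theorem~\ref{local}, and Section~\ref{S:local} deduces Theorem~\ref{local} from Theorems \ref{smooth} and \ref{unique}. These two are proved in Sections \ref{S:smooth} and \ref{S:unique}, which depend only on the preliminaries.

\section{Definitions and preliminaries}

We identify a site $x\in\Z^d$ with the tile $x+[0,1]^d$. We write $|x|$ for the $\ell^1$ norm, and $c,C$ for positive constants that may change from line to line.

\subsection{First-passage percolation and the Eden model}\label{S:FPP}

Give the sites independent exponential weights $\omega_x$ of mean $1$. A nearest-neighbor path $x_0,\dots,x_n$ has weight $\omega_{x_1}+\dots+\omega_{x_n}$. The starting site is not counted, and we ignore it when we say that paths meet or are disjoint. The \emph{passage time} $T(Y,F)$ is the least weight of a path from $Y$ to $F$, and a minimizing path is a \emph{geodesic}.

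Let $B(r)=\{x:T(0,x)\le r\}$. Since the weights are memoryless, $B(r)$ is a Markov process in which each perimeter site is added at rate $1$. Its jump chain is $A(t)$ \cite{Ri}. Given the history up to a stopping time $\tau$, the function $(T(0,\cdot)-\tau)_+$ has the law of $T(B(\tau),\cdot)$ computed with fresh weights. As in \cite{MRS}, we use $t$ for Eden time and $r$ for passage time.

The limit $\mu(x)=\lim_n\E T(0,nx)/n$ exists by subadditivity and extends to a norm on $\R^d$. Its unit ball is $\cB$. We put $\alpha=d\vol(\cB)$.

\subsection{Inequalities}

We use the following known results.

\emph{Concentration} \cite{BL}. If a Lipschitz function $g$ of finitely many weights satisfies $|\partial_xg|\le1$ and $\sum_x|\partial_xg|^2\le k$, then $\P(|g-\E g|\ge s)\le2e^{-c\min(s,s^2/k)}$.

\emph{Harris and BK} \cite{Ha,BK,Ke}. Increasing events are positively correlated. A \emph{path event} asserts that some member of a given family of self-avoiding paths has weight at most a given threshold, which may depend on the path. Such a path is a \emph{witness}. The probability that path events $G_1,\dots,G_k$ have pairwise disjoint witnesses is at most $\prod_j\P(G_j)$.

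\emph{Monotone coupling} \cite{Pre,KR}. If probability densities on $\R^n$ satisfy $f_1(x)f_2(y)\le f_1(x\vee y)f_2(x\wedge y)$ for all $x,y$, then $f_1$ stochastically dominates $f_2$.

\emph{Parallel volume} \cite{Kn,St}. For bounded $K\subset\R^d$, the function $s\mapsto\vol(K+s\cB)$ is locally absolutely continuous on $(0,\infty)$. Its derivative is $s^{d-1}g(s)$ with $g$ nonincreasing.

\emph{Log-concavity} \cite{Pr,LV}. Marginals of log-concave functions are log-concave. A log-concave probability density on $\R$ with variance $\sigma^2$ is bounded by $1/\sigma$.

\begin{lemma}\label{hazard}
Let $X$ be an infimum of path weights, each shifted by a constant. If $\P(a<X\le b)\ge p$, then $\|(X-a)_+\|_2\le C(b-a)/p$.
\end{lemma}
\begin{proof}
The weights have log-concave densities and $X$ is concave in them. Approximating by finitely many paths, we see that $G(s)=\P(X>s)$ is log-concave. Since $G(b)\le(1-p)G(a)$, we get $G(a+k(b-a))\le(1-p)^k$ for $k\ge1$.
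\end{proof}

\subsection{Approximation by the limit shape}

The next estimates are due, for bond weights, to Kesten, Talagrand and Alexander; see \cite{ADH,Al}. We include a proof for site weights.

\begin{lemma}\label{basic}
\begin{enumerate}[label=(\alph*)]
\item There is $c_0>0$ such that, except with probability $e^{-k}$, every self-avoiding path with $k$ steps that starts or ends at $0$ has weight greater than $c_0k$.
\item $\P\big(|T(0,x)-\mu(x)|\ge C|x|^{3/4}+s\big)\le Ce^{-cs^2/(|x|+s)}$ for all $s>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), there are at most $2(2d)^k$ paths, and each fails with probability at most $(ec_0)^k$.

For (b), let $g(x)=\E T(0,x)\le|x|$ and $k=\lceil C(|x|+s)\rceil$. By (a), the geodesic has at most $k$ steps except with probability $Ce^{-ck}$. Applying concentration to the minimum over such paths gives
\[
\P(|T(0,x)-g(x)|\ge s)\le Ce^{-cs^2/(|x|+s)}.
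\]
Since $g\ge\mu$, it remains to bound $g$ from above. Let $n=|x|$ be large and $m=\lceil n^{3/4}\rceil$. With positive probability the geodesic from $0$ to $nx$ has at most $Cn^2$ steps and weight at most $g(nx)+n^{3/2}$, and each of its subpaths with at most $m$ steps and displacement $v$ has weight at least $g(v)-m^{2/3}$. Cutting it up, we find vectors with $|v_j|\le m$, $\sum v_j=nx$ and $\sum g(v_j)\le g(nx)+Cn^{7/4}$.

Consider the polytope of coefficients $\lambda_j\in[0,1]$ with $\sum\lambda_j(v_j,g(v_j))=\frac1n\sum(v_j,g(v_j))$. A vertex has at most $d+1$ fractional coordinates. Rounding these down and using subadditivity gives $g(x)\le g(nx)/n+Cn^{3/4}$. Iterating, with $nx$ in place of $x$, yields $g(x)\le\mu(x)+Cn^{3/4}$.
\end{proof}

By the Borel--Cantelli lemma, almost surely for all large $r$,
\begin{equation}\label{uniform}
|T(x,y)-\mu(y-x)|\le C|x-y|^{3/4}+\log^2r\qquad\text{for }|x|,|y|\le r^2.
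\end{equation}
Hence, for each $\epsi>0$, all large $r$, $0\le r_0\le r$ and $r^\epsi\le s\le r$,
\begin{equation}\label{sandwich}
B(r_0)+(s-Cs^{3/4})\cB\subset B(r_0+s)\subset B(r_0)+(s+Cs^{3/4})\cB.
\end{equation}
The first inclusion is the triangle inequality. For the second, apply \eqref{uniform} from the last site of a geodesic that lies in $B(r_0)$, and note that single weights are $O(\log^2r)$.

\section{Proof of Theorems \ref{main} and \ref{jumps}}\label{S:top}

In this section we assume Theorem~\ref{local}. Neither the Betti numbers nor their jumps are local, so we approximate them by local statistics.

\begin{proof}[Proof of Theorem \ref{main}]
We use a surface-order form of the near additivity of Betti numbers (compare \cite{YSA}). For $i\ge1$, the function $f_R(A)=R^{-d}\beta_i(A\cap[0,R]^d)$ is a local statistic. We claim that every finite union of tiles $A$, with site perimeter of size $P$, satisfies
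\begin{equation}\label{additive}
|\beta_i(A)-N_{f_R}(A)|\le CP/R.
\end{equation}

Fix a grid of lattice cubes of side $R$. Start with a box made of grid cubes and containing $A$, and repeatedly cut boxes in two until only grid cubes remain. When a box is cut along a rectangle $\Pi$, the Mayer--Vietoris sequence shows that the sum of the $i$th Betti numbers of the pieces of $A$ changes by at most $\tilde\beta_i(A\cap\Pi)+\tilde\beta_{i-1}(A\cap\Pi)$. Here tildes denote reduced homology. Since $\Pi$ is contractible, the same sequence shows that $\tilde H_j(A\cap\Pi)$ is a summand of $\tilde H_j(\partial A\cap\Pi)$. So the change is at most the number of cells of $\partial A\cap\Pi$.

Every cell of $\partial A$ is a face of a perimeter tile, and it lies in a bounded number of the rectangles. It lies in a grid hyperplane for at most a fraction $d/R$ of the $R^d$ positions of the grid. Averaging over these positions gives \eqref{additive}.

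By \eqref{additive} and Theorem~\ref{local}, almost surely all limit points of $\beta_i(t)/t^{(d-1)/d}$ lie in a deterministic interval of length $C/R$. Letting $R\to\infty$ gives convergence to a constant. The constant is positive because $\beta_i(t)\ge ct^{(d-1)/d}$ with high probability \cite[Theorem 1]{MRS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jumps}]
Suppose that the tile $Q$ is added to $A$. For a complex $X\supset A\cap Q$, let
\[
k_j(X)=\dim\ker\big(\tilde H_j(A\cap Q)\to\tilde H_j(X)\big).
\]
By Mayer--Vietoris, $\beta_i$ changes by $k_{i-1}(A)+k_i(A)-\tilde\beta_i(A\cap Q)$. Let $\Lambda$ be the cube of side $2R+1$ centered on $Q$. Then
\[
k_j(A\cap\Lambda)\le k_j(A)\le k_j(A\cup\overline{\Lambda^c}),
\]
and the two outer terms are determined locally. Call $Q$ \emph{undecided} if they differ for some $j\ge0$.

We claim that at most $Ct/R$ of the first $t$ tiles are undecided when added. Choose a grid of side $R$ whose hyperplanes touch at most $Ct/R$ of these tiles. For a grid cube $D$, let
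\[
n_D=\sum_{j\ge0}\dim\ker\big(\tilde H_j(A\cap\partial D)\to\tilde H_j(A\cap D)\big).
\]
This is at most $C$ times the number of tiles of $A$ touching $\partial D$. Adding such a tile changes $n_D$ by at most $C$, and adding any other tile does not decrease it.

Now let $Q\subset D$ be undecided and disjoint from $\partial D$. Since $D\subset\Lambda$, some cycle $z$ in $A\cap Q$ bounds in $A\cup\overline{D^c}$ but not in $A\cap D$. Write $z=\partial a+\partial b$, with $a$ a chain in $A\cap D$ and $b$ a chain in $\overline{D^c}$. Then $\partial b$ is a cycle in $A\cap\partial D$ homologous to $z$ in $A\cap D$. It does not bound there before $Q$ is added, and it does afterward. So $n_D$ increases. Summing over $D$ proves the claim.

By Theorem~\ref{local} and bounded convergence, the probability that the next tile has any given local neighborhood converges. In particular, the probability that it is undecided converges, and by the claim its limit is at most $C/R$. For all other tiles the jump is determined locally. Letting $R\to\infty$ gives convergence.

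Finally, \cite[Theorem 3]{MRS} says that the jumps lie in the stated range, and that with high probability each value in the range occurs at least $ct$ times by time $t$. This gives the statement about positivity.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{S:local}

For finite nonempty $F$, let $V_F(r)$ be the number of $x$ such that $x+F$ meets $B(r)$, and write $V=V_{\{0\}}$. Let $f_F(A)=1\{0\in A,\ A\cap F=\emptyset\}$. A local statistic is a linear combination of indicators $1\{A\cap F\ne\emptyset\}$ with coefficients summing to zero. Hence $N_f(B(r))$ is a linear combination of differences $V_F(r)-V(r)$, and $f$ is a linear combination of translates of the $f_F$.

We first find the growth rate of $V_F$ over short polynomial times, then over bounded times. We then identify the local picture at the boundary.

\subsection{Growth over intermediate times}

We compare $B(r)$ with an inflated earlier ball, and repeat this over several scales. A single comparison of this kind is used for another purpose in \cite{AEK}.

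\begin{lemma}\label{meso}
Almost surely, for every $F$ and $\epsi>0$,
\[
V_F(r)-V_F(r-\ell)=(\alpha+o(1))\,\ell r^{d-1}\qquad\text{uniformly in }r^\epsi\le\ell\le r^{1-\epsi}.
\]
\end{lemma}
\begin{proof}
By \eqref{uniform}, $V(r)\le V_F(r)\le V(r+2\log^2r)$. Also, a long time interval can be tiled by much shorter ones. So it suffices to show that $p(\ell)=(V(r)-V(r-\ell))/\ell$ is asymptotic to $\alpha r^{d-1}$ when $\ell=r^a$, for each fixed $a\in(0,1)$.

Since $V(r)=\vol(\cB)r^d+O(r^{d-1/4})$, this holds for $a>3/4$. The lower bound holds for every $a$, since \eqref{sandwich} and the Brunn--Minkowski inequality give
\[
V(r)^{1/d}\ge V(r-\ell)^{1/d}+(1-o(1))\,\ell\vol(\cB)^{1/d}.
\]

For the upper bound let $a\le4/5$, and put $\ell'=r^{9a/8}$, $L=r^{5a/4}$ and $E=CL^{3/4}$. Thus $E\ll\ell\ll\ell'\ll L$. Let $\Phi(s)=\vol(B(r-L)+s\cB)$, so that $\Phi'(s)=s^{d-1}g(s)$ with $g$ nonincreasing. With $s_0=L-\ell-E$, \eqref{sandwich} gives
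\begin{align*}
\ell\,p(\ell)&\le\Phi(L+E)-\Phi(s_0)\le(1+o(1))\,\ell L^{d-1}g(s_0),\\
\ell'p(\ell')&\ge\Phi(s_0)-\Phi(L-\ell'+E)\ge(1-o(1))\,\ell'L^{d-1}g(s_0).
\end{align*}
So $p(r^a)\le(1+o(1))p(r^{9a/8})$. Finitely many such steps bring the exponent into $(4/5,9/10]$.
\end{proof}

\subsection{Growth over bounded times}

Let $r$ be an integer, $L=r^{1/(4d+4)}$ and $Y=B(r-2L)$. Write $\bar\E$ for expectation in the process restarted from $Y$ at time $r-2L$, and put $\bar V_F=\bar\E V_F$.

\begin{lemma}\label{micro}
Almost surely, for every $F$,
\begin{align}
\sup_{|s|\le L}|V_F(r+s)-\bar V_F(r+s)|&=o(r^{d-1}),\label{conc}\\
\bar V_F(r+s)-\bar V_F(r)&=(\alpha s+o(1))r^{d-1}\quad\text{for each fixed }s>0.\label{unit}
\end{align}
\end{lemma}
\begin{proof}
We may assume $0\in F$. In the restarted process,
\[
V_F(r+s)=\sum_x1\{T(Y,x+F)\le2L+s\}.
\]
Restrict to paths with at most $CL$ steps. By Lemma~\ref{basic}(a), this changes the sum with probability at most $e^{-cL}$, and changes its mean by $o(1)$. The indicators that remain random belong to sites of $B(r+C'L)\setminus Y$, by \eqref{sandwich}. By Lemma~\ref{meso} there are eventually at most $CLr^{d-1}$ of them. They split into $CL^d$ classes, each consisting of independent variables.

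Hoeffding's inequality now bounds the deviation by $CL^{d+1/2}r^{(d-1)/2}\log r=o(r^{d-1})$, except with conditional probability $e^{-c\log^2r}$. Apply this for all $s\in r^{-1}\Z$ and use the Borel--Cantelli lemma. Sites are added at rate at most $1$, so $\bar V_F$ grows by $O(Lr^{d-2})$ between consecutive values of $s$. Monotonicity gives \eqref{conc}.

Fix $s>0$, and let $\Delta(a)=\bar V_F(r+a+s)-\bar V_F(r+a)$ and $\ell=L^{\kappa/2}$. Summing Theorem~\ref{smooth} over the $O(Lr^{d-1})$ relevant sites gives
\[
\Delta(a')\le(1+o(1))\Delta(a)+o(r^{d-1})\qquad\text{for }-\ell\le a\le a'\le\ell.
\]
The average of $\Delta$ over the multiples of $s$ in $[-\ell,0]$ telescopes. By \eqref{conc} and Lemma~\ref{meso}, it is $(\alpha s+o(1))r^{d-1}$. The same holds on $[0,\ell]$. These two averages bound $\Delta(0)$ from above and below, which proves \eqref{unit}.
\end{proof}

From now on fix a realization for which these conclusions hold. By monotonicity and a diagonal argument, we can choose $w=w(r)\le L$ tending to infinity so slowly that, for each $F$, the error in \eqref{unit} is $o(r^{d-1})$ uniformly in $0\le s\le w$. Then for every local statistic,
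\begin{equation}\label{constant}
\bar\E N_f(B(r+s))=\bar\E N_f(B(r))+o(r^{d-1})\qquad\text{uniformly in }0\le s\le w.
\end{equation}
The expected perimeter is the derivative of $\bar V$. By \eqref{unit} and \eqref{constant} it is therefore $(\alpha+o(1))r^{d-1}$ throughout this range. Since $|N_f|$ is at most a constant times the perimeter, $\bar\E|N_f(B(r+s))|=O(r^{d-1})$.

\subsection{The local limit}

We produce stationary fronts by averaging, in the spirit of the construction of Busemann measures in \cite{DH}. For a site $x$, let $u_x=T(0,x+\cdot)-T(0,x)$ and $Z_x=\{u_x\le0\}$. Define a measure on $\R^d\times\R^{\Z^d}\times\{0,1\}^{\Z^d}$ by
\[
Q_r=\frac1{wr^{d-1}}\,\bar\E\sum_{x\in B(r+w)\setminus B(r)}\delta_{(x/r,\,u_x,\,Z_x)}.
\]
Write $(\theta,u,Z)$ for its coordinates. Its mass tends to $\alpha$, and $\theta$ concentrates near $\partial\cB$. The strong Markov property at time $T(0,x)$ says that
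\begin{equation}\label{markov}
\text{given $(\theta,u\wedge0,Z)$, the function $u_+$ has the law of $T(Z,\cdot)$.}
\end{equation}
In particular $u(y)_+$ is stochastically dominated by $T(0,y)$.

Translating the range of summation by a fixed $y$ changes $O(r^{d-1})$ terms in expectation. So it changes $Q_r$ by $O(1/w)$ in total variation. Since $u_x(y)=-u_{x+y}(-y)$, the measures $Q_r$ are tight. Take a subsequential limit and disintegrate it as $m(d\theta)Q_\theta$. For $m$-almost every $\theta$, the law of $u$ under $Q_\theta$ is shift invariant. Property \eqref{markov} passes to the limit, because $T(Z,y)$ is almost surely continuous in $Z\ni0$ by Lemma~\ref{basic}(a).

Along this subsequence, for continuous compactly supported $\varphi$,
\begin{equation}\label{palm}
\frac1{wr^{d-1}}\,\bar\E\int_r^{r+w}\sum_x\varphi(x/r)f_F(B(s)-x)\,ds\to\int\varphi(\theta)\,\E_{Q_\theta}\big(\min_Fu\big)_+\,m(d\theta).
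\end{equation}
Indeed, $x$ contributes during a time interval of length $(\min_Fu_x)_+$ beginning at $T(0,x)$, and these lengths are uniformly integrable. The intervals containing $r$ or $r+w$ number $O(r^{d-1})$ in expectation, and their remaining lengths have bounded conditional mean.

\emph{The slope.} Let $\bar h_\theta$ be the slope of $u$ under $Q_\theta$. Let $S$ be surface measure on $\partial\cB$ and $\n$ the outer unit normal. For smooth $\varphi$, a coordinate vector $e$ and $r\le s\le r+w$, summation by parts and the shape theorem give
\[
r^{1-d}\,\bar\E\sum_x\varphi(x/r)\big(1_{B(s)}(x)-1_{B(s)}(x+e)\big)\to\int_\cB\partial_e\varphi=\int_{\partial\cB}\varphi\,\n\cdot e\,dS.
\]
Compare this with \eqref{palm} for $F=\{e\}$ and $F=\{-e\}$. Since $\E u(e)_+-\E u(-e)_+=\E u(e)$, we obtain $\bar h_\theta\,m(d\theta)=\n\,S(d\theta)$. Consequently
\[
\int\theta\cdot\bar h_\theta\,m(d\theta)=\int_{\partial\cB}\theta\cdot\n\,dS=\alpha=m(\partial\cB).
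\]

Let $\mathcal I$ be the shift-invariant $\sigma$-field of $u$, and let $h$ be the slope of the ergodic component. For $v\in\Z^d$, the ergodic limit of $u(nv)/n$ is invariant under all shifts, so it equals $h\cdot v$. By \eqref{markov}, $h\cdot v\le\mu(v)$. Thus $h\cdot\theta\le1$, and the last display forces equality almost everywhere. It follows that $m=(\theta\cdot\n)S$. Since $\cB$ has a unique supporting hyperplane at $S$-almost every point, it also follows that $h=\n/(\theta\cdot\n)$ for almost every ergodic component.

\emph{The ergodic components are fronts.} Choose $v\in\Z^d$ with $h\cdot v<0$, and let $g$ be a bounded function of finitely many values of $u$. For a large box $\Lambda$, the average of $g(\tau_xu)$ over $x\in\Lambda+nv$ is close to $\E[g\mid\mathcal I]$ in $L^1$, uniformly in $n$. With probability tending to one as $n\to\infty$, it involves only negative values of $u$. So $\mathcal I\subset\sigma(u\wedge0)$ up to null sets. By \eqref{markov}, almost every ergodic component is a stationary front.

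By Theorem~\ref{unique}, the law of $u$ under $Q_\theta$ is the unique ergodic front $\pi_\theta$ of slope $\n/(\theta\cdot\n)$. So neither this law nor $m$ depends on the subsequence or on the realization. Take $\varphi=1$ near $\cB$ in \eqref{palm}, and use \eqref{conc}, \eqref{constant} and linearity. As $r\to\infty$ through all real values,
\begin{equation}\label{formula}
\frac{N_f(B(r))}{r^{d-1}}\to\int_{\partial\cB}\E_{\pi_\theta}\Big[\int_\R f(\{u\le s\})\,ds\Big]\,(\theta\cdot\n)\,S(d\theta).
\end{equation}
For the perimeter we have already found that the limit is $\alpha$. Since $A(t)=B(r)$ when $t=V(r)\sim\vol(\cB)r^d$, Theorem~\ref{local} follows.\qed

\section{Proof of Theorem \ref{smooth}}\label{S:smooth}

We condition on the geodesic and on all weights off it. What remains is a one-dimensional chain of weights, constrained by the possible detours. We show that the total weight of such a chain has polynomially large variance if the chain can be cut in two at polynomial cost in probability. Geodesics have this property because there are only polynomially many places to cut them.

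\subsection{Constrained chains}

Let $\omega_1,\dots,\omega_n$ be independent exponentials of mean $1$. For each integer interval $J\subset[1,n]$, write $\omega_J=\sum_{i\in J}\omega_i$ and fix $c_J\in(0,\infty]$. Let
\[
\cK_I=\{\omega_J\le c_J\text{ for all }J\subset I\},\qquad\cK=\cK_{[1,n]},\qquad\nu=\P(\,\cdot\mid\cK),
\]
and define
\[
\cost(z)=\log\frac{\P(\cK_{[1,z]})\,\P(\cK_{(z,n]})}{\P(\cK)}.
\]

\begin{lemma}\label{chain}
For every $b\ge1$ there is $\eta>0$ with the following property. Suppose that $[1,n]$ is divided into $4^m$ intervals. Suppose that each contains an index $z$ with $\cost(z)\le bm$ and an index $i$ with $\E_\nu\omega_i\ge c_1>0$. Then $\Var_\nu\omega_{[1,n]}\ge\frac13c_1^2(1+\eta)^{m/8}$.
\end{lemma}
\begin{proof}
All expectations and norms are taken under $\nu$. Mark one such $z$ in each interval. Group the intervals in fours, repeatedly, to form a tree of depth $m$. We track two quantities on this tree.

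The first is a conditional variance. Let $\zeta_I=\omega_I-\E[\omega_I\mid\omega_i,\ i\notin I]$ and $v(I)=\E\zeta_I^2$. For $J\subset I$ we have $\zeta_J=\zeta_I-\E[\zeta_I\mid\omega_i,\ i\notin J]$, so
\begin{equation}\label{pyth}
\|\zeta_I-\zeta_J\|_2^2=v(I)-v(J).
\end{equation}
Given the other weights, $\omega_i$ has a nonincreasing density on $[0,\infty)$. Its conditional variance is therefore at least a third of its squared conditional mean. Thus $v\ge c_1^2/3$ at the leaves.

The second measures the room that the past leaves for the future. Let
\[
q_z=\frac{\P(\cK\mid\omega_1,\dots,\omega_z)}{\P(\cK_{(z,n]})}\le1,\qquad M_I=\max\{\log q_z:z\in I\text{ marked}\}.
\]
Since $\E[1/q_z]\le e^{\cost(z)}$, we have $\E M_I\ge-bm$ at the leaves.

We claim that, for small $\eta=\eta(b)$, every interval $I$ with children $I_1<I_2<I_3<I_4$ satisfies
\begin{equation}\label{dichotomy}
v(I)\ge(1+\eta)\min\{v(I_2),v(I_4)\}\qquad\text{or}\qquad\E|M_{I_1}-M_{I_3}|\ge8b.
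\end{equation}
This suffices, by an argument modeled on that of Dekking and Host \cite{DeH}. We have $M_I\ge\frac14\sum_jM_{I_j}+\frac14|M_{I_1}-M_{I_3}|$. So the quantity
\[
\frac{\log v(I)}{\log(1+\eta)}+\frac{\E M_I}{8b}
\]
exceeds its average over the children of $I$ by at least $1/4$. From the leaves to the root it gains $m/4$, of which the second term accounts for at most $m/8$.

To prove \eqref{dichotomy}, suppose that the first alternative fails. Write $v=v(I_2)$, $e=\max I_3$, $\xi=\omega_{I_2}$ and $y=(\omega_i:i\le e,\ i\notin I_2)$.

\emph{Step 1: given only $y$, the sum $\xi$ is spread out.} The density $p(\xi,y)$ is log-concave. Let $W$ be $\xi$ minus a mode of $p(\cdot,y)$. Then $\E[W\zeta_{I_2}]=v$ and $\E[W\zeta_{I_4}]=0$. By \eqref{pyth}, $\|\zeta_{I_2}-\zeta_{I_4}\|_2\le3\sqrt{\eta v}$. Hence $\|W\|_2^2\ge v/(9\eta)$.

The function
\[
\psi(s)=\iint\min\{p(\xi,y),p(\xi-s,y)\}\,d\xi\,dy
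\]
is continuous and log-concave, with $\psi(0)=1$ and $\psi(\infty)=0$. Choose $s_0>0$ with $\psi(s_0)=1/2$. By unimodality, $\nu(|W|\ge s)\le2\psi(s)\le2^{1-s/s_0}$ for $s\ge s_0$. Therefore $s_0^2\ge c\|W\|_2^2\ge cv/\eta$.

\emph{Step 2: an ordered coupling.} Given $y$, use as coordinates the sums $\omega_{[i,\max I_2]}$ for $i\in I_2$, and $-\omega_{(e,j]}$ for $j>e$. One of them is $\xi$. Each constraint, including $\omega_i\ge0$, bounds a single coordinate or a difference of two coordinates. So the conditional density is the exponential of a linear function times the indicator of a sublattice. By the monotone coupling inequality, the coordinates are stochastically increasing in $\xi$.

Sample $(\xi,y)$ from the probability density $2\min\{p(\xi,y),p(\xi-s_0,y)\}$. Then sample $\omega,\omega'\in\R^e$ from $\nu$ conditioned on $(\xi,y)$ and on $(\xi-s_0,y)$, respectively. By Strassen's theorem we can arrange that $\omega'_J\le\omega_J$ for every final segment $J$ of $I_2$. The two configurations agree off $I_2$, and each has law at most twice the marginal of $\nu$.

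\emph{Step 3: $\omega'$ leaves much more room.} Let $\mathcal D=\{|\zeta_{I_2}|\ge s_0/2\}$. By Step 1, $\nu(\mathcal D)\le\delta/8$, where $\delta=C\eta$. By Doob's maximal inequality, with probability at least $1/2$ both $\omega$ and $\omega'$ satisfy
\[
\nu(\mathcal D\mid\text{first $z$ coordinates})\le\delta\qquad\text{for all }z\le e.
\]
Suppose that they do, and fix $z\in I_3$. Let $\mathcal C,\mathcal C'\subset\R^{n-z}$ be the sets of continuations that extend the first $z$ coordinates of $\omega$ and $\omega'$ to an element of $\cK$. An interval ending after $z$ meets $I_2$ in a final segment, if at all. So $\mathcal C\subset\mathcal C'$.

For a common continuation, the two values of $\zeta_{I_2}$ differ by $s_0$. So at least one of the two completed configurations lies in $\mathcal D$. This gives $\P(\mathcal C)\le\delta\P(\mathcal C)+\delta\P(\mathcal C')$, and hence $q_z(\omega)\le2\delta q_z(\omega')$.

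Thus $M_{I_3}(\omega')-M_{I_3}(\omega)\ge\log(1/2\delta)$, while $M_{I_1}$ is the same for both. It follows that $4\E|M_{I_1}-M_{I_3}|\ge\frac12\log(1/2\delta)$. For small $\eta$ this is the second alternative in \eqref{dichotomy}.
\end{proof}

\subsection{Cutting a geodesic}

We may assume that $Y\cap F=\emptyset$. Write $T=T(Y,F)$. Let $\Gamma=(x_1,\dots,x_n)$ be the almost surely unique geodesic, with its starting site $x_0\in Y$ omitted.

For a possible value $\gamma$ of $\Gamma$ and an interval $J\subset[1,n]$, let $c_J$ be the least weight of a detour off $\gamma$ that replaces the sites indexed by $J$. The detour may start anywhere in $Y$ if $1\in J$, and may end anywhere in $F$ if $n\in J$. Then $\gamma$ is optimal exactly when $\cK$ holds. Indeed, on $\cK$, induction over successive visits to $\gamma$ shows that no path from $Y$ reaches $x_j$ with weight less than $\omega_{[1,j]}$, or reaches $F$ with weight less than $\omega_{[1,n]}$. So, given $\Gamma$ and the weights off it, the weights on it have a law $\nu$ as above.

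Let $\epsi=1/100$, $K=\lceil C_1\log L\rceil$ and $\Lambda=[-L^2,L^2]^d$. Let $\mathcal E$ be the event that
\begin{itemize}
\item all weights in $\Lambda$ are at most $K$;
\item every self-avoiding path with $k\ge K$ steps and an endpoint in $\Lambda$ has weight at least $c_0k$;
\item $|T(x,y)-\mu(y-x)|\le\epsi T(x,y)+K$ for all $x,y\in\Lambda$.
\end{itemize}
By Lemma~\ref{basic}, $\P(\mathcal E^c)\le L^{-7}$ if $C_1$ is large.

For each nonzero $v\in\Z^d$ fix $h_v$ with $h_v\cdot v=\mu(v)$ and $h_v\cdot x\le\mu(x)$ for all $x$. Consider pairs $(R,w)$ of the following form. The site $w$ lies in $\Lambda$. The set $R$ is obtained from a half-space $\{x:h_v\cdot(x-w)<0\}$, with $|v|\le L^2$, by adding one lattice path and deleting another. Each of these paths has at most $CK$ steps and begins within distance $1$ of $w$. There are at most $L^{C'}$ such pairs. Call $z\in[1,n)$ a \emph{cut} of $\gamma$ if some such pair has $w=x_z$, with $x_1,\dots,x_z\in R$ and $x_{z+1},\dots,x_n\notin R$.

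\begin{lemma}\label{cuts}
\begin{enumerate}[label=(\alph*)]
\item On $\mathcal E\cap\{L\le T\le3L\}$, the geodesic lies in $\Lambda$ and has at least $cL/\log L$ cuts.
\item Except with probability $L^{-4}$, every cut $z$ of $\Gamma$ has $\cost(z)\le C\log L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The geodesic has at most $3L/c_0$ steps, so it lies in $\Lambda$. Let $h=h_{x_n-x_0}$, $\Delta=K/\epsi$ and $N=\lceil T/\Delta\rceil$. For $0\le k\le N$, let $z_k$ be the last index with $\omega_{[1,z_k]}\le k\Delta$. These indices divide $\Gamma$ into blocks of weight at most $(1+\epsi)\Delta$. Each block has at most $CK$ steps, and $h\cdot x$ varies over it by at most $(1+4\epsi)\Delta$. So the numbers
\[
\delta_k=1+4\epsi-h\cdot(x_{z_k}-x_{z_{k-1}})/\Delta
\]
are nonnegative. Their sum is at most $6\epsi N$, because $h\cdot(x_n-x_0)\ge(1-\epsi)T-K$.

By the one-sided maximal inequality, at most $24\epsi N$ values of $k$ admit a run of $\delta$'s, ending at $k$ or beginning at $k+1$, with average above $1/2$. For every other $k\in(0,N)$ we have $\pm h\cdot(x_{z_{k\pm j}}-x_{z_k})\ge j\Delta/2$ for all admissible $j$. Hence all sites more than three blocks from $z_k$ lie strictly on the appropriate side of the hyperplane through $x_{z_k}$. So $z_k$ is a cut.

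(b) Suppose that $(R,w)$ separates $\gamma$ at $z$. On $\cK_{[1,z]}$, the first part of $\gamma$ is the optimal path from $Y$ to $w$ inside $R$. On $\cK_{(z,n]}$, the second part is the optimal path from $w$ to $F$ outside $R$. So for each $(R,w)$, almost surely at most one pair $(\gamma,z)$ satisfies both events. The two events are independent given the weights off $\gamma$. Therefore
\[
\E\sum_{z\text{ a cut of }\Gamma}e^{\cost(z)}\le\sum_\gamma\ \sum_{z\text{ a cut of }\gamma}\P(\cK_{[1,z]}\cap\cK_{(z,n]})\le L^{C'}.
\]
Now apply Markov's inequality.
\end{proof}

We can now finish the proof of Theorem~\ref{smooth}. Call the conditioning data \emph{good} if the conclusions of Lemma~\ref{cuts} hold and $\nu(\mathcal E^c)\le L^{-3}/2$. The probability that $T\in[L,3L]$ and the data are not good is at most $L^{-3}$.

Fix good data. Let $g$ be the conditional density of $T$, which is log-concave, and define $s_*$ by $\nu(T\le s_*)=L^{-3}$. Add the constraint $\omega_{[1,n]}\le s_*$ to the chain. This raises the cost of each cut by $3\log L$, and $\mathcal E$ still has probability at least $1/2$.

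Choose $m$ with $L^{1/2}\le4^m<4L^{1/2}$. Divide $[1,n]$ into $4^m$ intervals, each of length at least $K$ and containing a cut. By the definition of $\mathcal E$, each contains a weight whose mean is at least $c_0/2$. Lemma~\ref{chain} now applies with $b=b(d)$. It shows that $T$ has variance at least $L^{2\kappa}$ in the new chain, for some $\kappa=\kappa(d)\in(0,1)$.

Put $\lambda=L^{-\kappa}$. The new density is bounded by $\lambda$, so $g(s_*)\le\lambda\int_{-\infty}^{s_*}g$. By log-concavity, the slope of $\log g$ is then at most $\lambda$ to the right of $s_*$. Hence $g(s+a)\le e^{\lambda a}g(s)$ for $s\ge s_*$, and $\nu(T\le s_*+a)\le e^{\lambda a}L^{-3}$. Together these give
\[
\nu(T\in J)\le e^{\lambda a}\big(\nu(T\in J-a)+L^{-3}\big).
\]
Averaging over the data proves the theorem.\qed

\section{Proof of Theorem \ref{unique}}\label{S:unique}

Fix $h$ with $\max_{x\in\cB}h\cdot x=1$, and put
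\[
\tT(x,y)=T(x,y)-h\cdot(y-x).
\]
This satisfies the triangle inequality and has nonnegative mean. We will show that, at suitable scales, there is a fixed chance of a path fast enough to attract the geodesics of both fronts.

\begin{lemma}\label{shortcut}
There are constants $c,C$ such that, for arbitrarily large $\sigma$, some $v\in\Z^d$ satisfies
\[
\P(\tT(0,v)\le-2\sigma)\ge c\qquad\text{and}\qquad\|\tT(0,v)_+\|_2\le C\sigma.
\]
\end{lemma}

We first derive the theorem from the lemma. The idea that a fast path attracts other geodesics is used in the plane in \cite{DEP}.

\begin{proof}[Proof of Theorem \ref{unique}]
Let $u^1,u^2$ be stationary fronts of slope $h$. Take their sets $Z^1,Z^2$ independent of each other and of one common family of weights. Fix a finite set $F\ni0$, and take $v,\sigma$ from Lemma~\ref{shortcut}, with $\sigma$ large in terms of $F$. The constants $c$ below do not depend on $F$.

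The variable $u^i(v)-h\cdot v+\sigma/2$ has mean $\sigma/2$. Since $h\cdot v>0$ and $0\in Z^i$, its positive part is stochastically dominated by $\tT(0,v)_++\sigma/2$. By the Cauchy--Schwarz inequality, it is positive with probability at least $c$. The increments of $u^i$ on $v+F$ have a fixed law, so
\begin{equation}\label{late}
\P\big(T(Z^i,v+F)>h\cdot v-\sigma\big)\ge c.
\end{equation}

The oscillation of $T(0,\cdot)$ on $v+F$ has mean at most $C_F$. So we can choose $s$ in $[h\cdot v-2\sigma,\,h\cdot v-\sigma]$ which lies between its minimum and maximum with probability at most $C_F/\sigma$. Consider the events
\[
G=\{T(0,v+F)\le s\},\qquad H=\{T(Z^1\cup Z^2,v+F)\le s\}.
\]
Then $\P(G)\ge c$. Harris's inequality, applied given $Z^1,Z^2$, and \eqref{late} show that $\P(H^c)\ge c$. By the BK inequality, $G$ and $H$ have disjoint witnesses with probability at most $\P(G)\P(H)$. So with probability at least $\P(G)\P(H^c)-C_F/\sigma\ge c$, we have $T(0,y)\le s$ for all $y\in v+F$, and every witness for $G$ meets every witness for $H$.

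On this event, for $y,y'\in v+F$, the geodesic from $Z^i$ to $y$ meets the geodesic from $0$ to $y'$ at some site $z$. Therefore
\[
T(Z^i,y)-T(Z^i,y')\ge T(z,y)-T(z,y')\ge T(0,y)-T(0,y').
\]
Exchanging $y$ and $y'$ gives equality. Also $T(Z^i,y)>0$, since an empty witness meets nothing.

We have thus coupled the increments of $u^1$ and $u^2$ on $v+F$ so that they agree with probability at least $c$. By stationarity, the laws of $u^1|_F$ and $u^2|_F$ are at total variation distance at most $1-c$, for every $F$. So the two laws are not mutually singular. If they are ergodic, they are equal.
\end{proof}

\subsection{Proof of Lemma \ref{shortcut}}

Let $\rho(x)=\E\tT(0,x)_+$. This function is subadditive, and $\E\tT(0,x)_-\le\rho(x)$. Put
\[
S_r=\{x:\rho(x)\le r\},\qquad U_r=S_r-S_r.
\]
Then $0\in S_r\subset U_r$ and $S_r+S_{r'}\subset S_{r+r'}$, and $S_2$ contains the neighbors of $0$. These sets will serve as boxes. Since we know nothing about their shape, we work only with their cardinalities.

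\emph{Step 1: doubling scales.} Let $|x|$ be large, $L=\mu(x)/2$ and $a=L^\kappa$. Suppose that $\E|\tT(0,x)|\le a/30$. Then $T(0,x)$ lies in $J=[L,3L]\cap[h\cdot x-a/3,\,h\cdot x+a/3]$ with probability at least $0.8$, and in $J-a$ with probability at most $0.1$. This contradicts Theorem~\ref{smooth}. So $\rho(x)\ge c|x|^\kappa$, and $|S_R|=o(R^k)$ for some $k$.

There are therefore arbitrarily large $R$ such that $|S_s|\ge\frac12(s/R)^k|S_R|$ for all $1\le s\le R$. Fix one, and put $r=R/40$. Ruzsa's inequality $|S|\,|S-S|\le|S+S|^2$ \cite{TV} gives
\begin{equation}\label{doubling}
|U_{20r}|\le C\delta^{-k}|S_{\delta r}|\qquad\text{for }1/r\le\delta\le1.
\end{equation}
All constants below are independent of $r$.

\emph{Step 2: from boxes to points.} Let $D_\sigma(a,b)=\min\{\tT(x,y):x\in a+S_\sigma,\ y\in b-S_\sigma\}$. We claim that
\begin{equation}\label{connect}
\P(\tT(a,b)\le s+20\sigma)\ge0.8\,\P(D_\sigma(a,b)\le s).
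\end{equation}
Note that $\P(\tT(0,v)\le10\sigma)\ge0.9$ for $v\in S_\sigma$. Run the growth process in which each $x\in a+S_\sigma$ is seeded at time $h\cdot x$. Stop when some $y\in b-S_\sigma$ is occupied at a time at most $s+h\cdot y$. This happens exactly when $D_\sigma(a,b)\le s$. The further time needed to reach $b$ is dominated by an independent copy of $T(y,b)$. So with probability at least $0.9\,\P(D_\sigma(a,b)\le s)$, some $x\in a+S_\sigma$ has $\tT(x,b)\le s+10\sigma$.

Next grow the sets $\{x:T(x,b)\le r'\}$ as $r'$ increases. In this process each member brings in all its neighbors once its own weight has elapsed. Stop when an $x$ as above first enters. By memorylessness, the further time until $a$ enters is dominated by an independent copy of $T(a,x)$. This proves \eqref{connect}.

\emph{Step 3: cheap paths exist.} Fix $\epsi\in(0,1)$, and let $r\ge2/\epsi$. Let $G_a$ be the event that there are $x\in a+U_r$ and $y\in x+U_{2r}$ with
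\begin{equation}\label{cheap}
\text{(i) }\tT(x,y)\le-\epsi r,\qquad\text{or}\qquad\text{(ii) }y-x\notin U_r\text{ and }\tT(x,y)\le3\epsi r.
\end{equation}
We claim that $\P(G_0)\ge2p_0$, where $p_0>0$ does not depend on $\epsi$.

Choose a maximal set $\mathcal N\ni0$ whose translates $a+S_r$ are disjoint. Then $\mathcal N+U_r=\Z^d$. Any translate of $U_{4r}$ contains at most $|U_{5r}|/|S_r|$ points of $\mathcal N$. By \eqref{doubling}, this is at most a constant $M$.

Choose $\theta\in\partial\cB$ with $h\cdot\theta=1$. The geodesic from $0$ to a site nearest $n\theta$ has $\tT=o(n)$ in probability. Starting at $y_0=0$, let $y_{j+1}$ be the first site on it after $y_j$ such that $y_{j+1}-y_j\notin U_r$ or $\tT(y_j,y_{j+1})\le-\epsi r$. Each piece has displacement in the finite set $U_{2r}$. So the number $m$ of complete pieces is at least $c(r)n$.

Every piece, including a final incomplete one, has $\tT\ge-\epsi r-1\ge-2\epsi r$, and the total is $o(m)$. Hence, with probability tending to one as $n\to\infty$, at least $m/2$ complete pieces have $\tT\le3\epsi r$.

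Choose $a_j\in\mathcal N$ with $y_j\in a_j+U_r$ and $a_0=0$. Then $a_{j+1}-a_j\in U_{4r}$, and the pieces just found are disjoint witnesses for the corresponding events $G_{a_j}$. By the BK inequality, this has probability at most
\[
\sum_{m\ge c(r)n}(2M)^m\,\P(G_0)^{m/2}.
\]
So $\P(G_0)\ge(2M)^{-2}$, as claimed.

\emph{Step 4: fast paths exist.} Let $G$ be the event that $\tT(x,y)\le-\epsi r$ for some $x,y\in U_{5r}$. We show that $\P(G)\ge c$ for a suitable constant $\epsi$. This is clear if (i) in \eqref{cheap} occurs, for $a=0$, with probability at least $p_0$. Otherwise (ii) does.

Let $\delta<1/2$ be a small constant. A pair $(x,y)$ satisfying (ii) gives $|S_{\delta r}|^2$ pairs $(a,b)=(x-s,y+s')$ with $s,s'\in S_{\delta r}$. Each lies in $U_{4r}^2$ and has $D_{\delta r}(a,b)\le3\epsi r$. Moreover $b-a\notin S_r$, since otherwise $y-x=(b-a)-(s+s')\in U_r$. By averaging and \eqref{doubling}, there is a deterministic pair $a,b\in U_{4r}$ with
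\[
\rho(b-a)>r\qquad\text{and}\qquad\P(D_{\delta r}(a,b)\le3\epsi r)\ge p_1.
\]
Here $p_1>0$ depends on $\delta$ but not on $\epsi$.

Suppose that $\P(G)\le\min\{p_1/2,\,0.1\}$. Then $D_{\delta r}(a,b)$ lies in $(-\epsi r,3\epsi r]$ with probability at least $p_1/2$. If $\epsi$ is small in terms of $\delta$, Lemma~\ref{hazard} gives $\P(D_{\delta r}(a,b)\le\delta r)\ge0.9$. By \eqref{connect},
\[
\P(-\epsi r<\tT(a,b)\le21\delta r)\ge0.72-\P(G)>0.6.
\]
A second application of Lemma~\ref{hazard} gives $\rho(b-a)\le C\delta r$, with $C$ absolute. For small $\delta$ this contradicts $\rho(b-a)>r$. Fix such $\delta$ and $\epsi$. Then $\P(G)\ge c$.

\emph{Step 5: conclusion.} The same averaging, now applied to $G$, gives $a,b\in U_{6r}$ with $\P(D_{\epsi r/40}(a,b)\le-\epsi r)\ge c$. Put $v=b-a$. By \eqref{connect}, $\P(\tT(0,v)\le-\epsi r/2)\ge c$.

Write $v=v_1-v_2$ with $v_1,v_2\in S_{12r}$. Since $\tT(0,v)\ge\tT(0,v_1)-\tT(v,v_1)$, we have $\E\tT(0,v)_-\le24r$. So $\P(-Cr<\tT(0,v)\le0)\ge c$ for a large constant $C$. Lemma~\ref{hazard} now gives $\|\tT(0,v)_+\|_2\le Cr$. Taking $\sigma=\epsi r/4$ proves Lemma~\ref{shortcut}.\qed

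\section{Open problems}

Formula \eqref{formula} identifies the limits but does not compute them, and our proof gives no rate of convergence. In particular, we cannot compare the constants $C_{i,d}$ for different values of $i$.

It is also conjectured in \cite{MRS} that the fraction of the perimeter lying in the unbounded component of the complement converges. We have not proved this. By Theorem~\ref{local}, it would suffice to show that holes of diameter greater than $R$ eventually carry a fraction of the perimeter that tends to zero as $R\to\infty$.

Finally, we have used both the memorylessness and the log-concavity of the exponential distribution. It would be interesting to know whether Theorem~\ref{local} holds for first-passage percolation with any continuous weight distribution having light tails.

\begin{thebibliography}{99}
\bibitem{AH} D.~Ahlberg and C.~Hoffman. Random coalescing geodesics in first-passage percolation. arXiv:1609.02447.
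\bibitem{Al} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25, 1997.
\bibitem{AEK} G.~Amir, D.~Elboim and G.~Kozma. No coexistence in the two-type Richardson model when one side is stronger than the other. arXiv:2611.30382.
\bibitem{ADH} A.~Auffinger, M.~Damron and J.~Hanson. \emph{50 Years of First-Passage Percolation}. Amer. Math. Soc., 2017.
\bibitem{BK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22, 1985.
\bibitem{BL} S.~Bobkov and M.~Ledoux. Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution. \emph{Probab. Theory Related Fields} 107, 1997.
\bibitem{Bo} G.~Bouch. The expected perimeter in Eden and related growth processes. \emph{J. Math. Phys.} 56, 2015.
\bibitem{CD} J.~T. Cox and R.~Durrett. Some limit theorems for percolation processes with necessary and sufficient conditions. \emph{Ann. Probab.} 9, 1981.
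\bibitem{DGLS} M.~Damron, J.~Gold, W.-K. Lam and X.~Shen. On the number and size of holes in the growing ball of first-passage percolation. arXiv:2205.09733.
\bibitem{DH} M.~Damron and J.~Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. \emph{Comm. Math. Phys.} 325, 2014.
\bibitem{DHL} M.~Damron, J.~Hanson and W.-K. Lam. The size of the boundary in first-passage percolation. \emph{Ann. Appl. Probab.} 28, 2018.
\bibitem{DeH} F.~M. Dekking and B.~Host. Limit distributions for minimal displacement of branching random walks. \emph{Probab. Theory Related Fields} 90, 1991.
\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled. Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation. arXiv:2204.02332.
\bibitem{Eden} M.~Eden. A two-dimensional growth process. \emph{Proc. Fourth Berkeley Symp. Math. Statist. Probab.}, vol.~IV, 1961.
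\bibitem{El} D.~Elboim. Small ball probabilities for the passage time in planar first-passage percolation. arXiv:2406.10971.
\bibitem{Ha} T.~E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.} 56, 1960.
\bibitem{HMQW} D.~Hua, F.~Manin, T.~Queer and T.~Wang. Local behavior of the Eden model on graphs and tessellations of manifolds. arXiv:2212.14146.
\bibitem{KR} S.~Karlin and Y.~Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10, 1980.
\bibitem{Ke} H.~Kesten. Aspects of first passage percolation. \emph{Lecture Notes in Math.} 1180, Springer, 1986.
\bibitem{Kn} M.~Kneser. \"Uber den Rand von Parallelk\"orpern. \emph{Math. Nachr.} 5, 1951.
\bibitem{Le} F.~Leyvraz. The ``active perimeter'' in cluster growth models: a rigorous bound. \emph{J. Phys. A} 18, 1985.
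\bibitem{LV} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30, 2007.
\bibitem{MRS} F.~Manin, \'E.~Rold\'an and B.~Schweinhart. Topology and local geometry of the Eden model. arXiv:2005.12349.
\bibitem{NP} C.~M. Newman and M.~S.~T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23, 1995.
\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.
\bibitem{PP} R.~Pemantle and Y.~Peres. Planar first-passage percolation times are not tight. In \emph{Probability and Phase Transition}, Kluwer, 1994.
\bibitem{Pr} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.
\bibitem{Pre} C.~J. Preston. A generalization of the FKG inequalities. \emph{Comm. Math. Phys.} 36, 1974.
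\bibitem{Ri} D.~Richardson. Random growth in a tessellation. \emph{Proc. Cambridge Philos. Soc.} 74, 1973.
\bibitem{St} L.~L. Stach\'o. On the volume function of parallel sets. \emph{Acta Sci. Math. (Szeged)} 38, 1976.
\bibitem{TV} T.~Tao and V.~Vu. \emph{Additive Combinatorics}. Cambridge Univ. Press, 2006.
\bibitem{YSA} D.~Yogeshwaran, E.~Subag and R.~J. Adler. Random geometric complexes in the thermodynamic regime. \emph{Probab. Theory Related Fields} 167, 2017.
\end{thebibliography}
\end{document}
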